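\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\OO{\mathcal{O}}
\def\LL{\mathcal{L}}
\def\eps{\varepsilon}

\begin{document}

\title[Comparison of solutions at the incoming boundary]{Kinetic Fokker--Planck equations with measurable coefficients: comparison of solutions at the incoming boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider kinetic Fokker--Planck equations with bounded measurable coefficients, in divergence or nondivergence form, in a domain with an absorbing wall. Their solutions vanish to infinite order on the incoming boundary. We prove that, in every $C^1$ domain, any two bounded positive solutions are nevertheless locally comparable up to the whole boundary, including its incoming part.

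The estimate is uniform over graph domains whose Lipschitz constant is small in terms of the ellipticity. We show that this smallness cannot be removed, even for convex domains, and that the quotient of two solutions need not have a limit at any incoming point of a half-space.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $\Omega\subset\R^n$ be an open set of class $C^1$ with outer normal $\nu$. For $x\in\Omega$, consider the kinetic Fokker--Planck equation
\begin{equation}\label{div}
\partial_tf+v\cdot\nabla_xf={\rm div}_v(A\nabla_vf)+b\cdot\nabla_vf,
\end{equation}
or its nondivergence counterpart
\begin{equation}\label{nondiv}
\partial_tf+v\cdot\nabla_xf={\rm tr}(AD^2_vf)+b\cdot\nabla_vf,
\end{equation}
with the absorbing condition
\[
f=0\quad\text{on}\quad\gamma_-=\{(t,x,v):\ x\in\partial\Omega,\ v\cdot\nu(x)<0\}.
\]
The coefficients are Borel functions of $z=(t,x,v)$, and $A$ is symmetric with $0<\lambda\,{\rm Id}\le A\le\Lambda\,{\rm Id}$. We call such functions $f$ \emph{absorbed solutions}; see Definition~\ref{defsol}.

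Absorbed solutions are extremely small near the incoming boundary $\gamma_-$. The model is the positive solution $\phi$ of $v\phi_x=\phi_{vv}$ in $\{x>0\}$ computed in \cite{GJW}, which behaves like $xv^{-5/2}e^{-v^3/9x}$ when $0<x<v^3$. For measurable coefficients there is no explicit profile, and the standard estimates determine the exponent only up to a multiplicative constant. This leaves open whether two positive solutions vanish at the same rate. We prove that they do.

For elliptic and parabolic equations with measurable coefficients, the corresponding statement is the classical boundary Harnack inequality \cite{CFMS,FSY}. For kinetic equations, the interior Harnack inequality is due to Golse, Imbert, Mouhot, and Vasseur \cite{GIMV} in the case \eqref{div}, and to a recent preprint of Hao and Zhang \cite{HZ} in the case \eqref{nondiv}. The boundary regularity of a single solution is studied in \cite{HJV,S,Z,KW1}. Boundary Harnack inequalities are known for boundaries that are graphs in a \emph{velocity} direction \cite{NP,LN}. Such boundaries are not characteristic and have no incoming part.

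The work closest to ours is that of Kim and Weidner \cite{KW2}. For H\"older continuous $A$ and sufficiently smooth $\Omega$, they find the optimal regularity of the quotient of two solutions near the grazing set $\{x\in\partial\Omega,\ v\cdot\nu=0\}$. Their estimates hold outside the incoming layer $\{{\rm dist}(x,\partial\Omega)\le-(v\cdot\nu)^3\}$, and they propose rough spatial domains as an open direction. The only comparison results we know inside that layer concern Langevin dynamics in one space dimension \cite{R,T}.

Our main result excludes no region and assumes no regularity of the coefficients.

\begin{thm}\label{thm:global}
Let $\Omega\subset\R^n$ be a connected open set of class $C^1$, let $I$ be an open interval, and assume $|b|\le b_0(1+|v|)$. Let $f$ and $g\ge0$ be absorbed solutions of the same equation, \eqref{div} or \eqref{nondiv}, in $D=I\times\Omega\times\R^n$, with $f$ bounded. Let $z_*=(t_*,x_*,v_*)\in D$, and let $\mathcal K\subset I\times\overline\Omega\times\R^n$ be a compact set on which $t>t_*$. Then
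\[
g(z_*)\,|f|\le C\,\|f\|_{L^\infty(D)}\;g\qquad\text{in }\mathcal K\cap D,
\]
where $C$ depends only on $n$, $\lambda$, $\Lambda$, $b_0$, $I$, $\Omega$, $\mathcal K$, and $z_*$.
\end{thm}

In particular, the quotient of two bounded positive absorbed solutions is locally bounded above and below, up to the whole boundary.

It is observed in \cite{KW2}, where source terms are allowed, that quotients can be unbounded in the incoming layer. Theorem~\ref{thm:global} concerns equations without source, and it cannot be localized to a neighborhood of an incoming point. Indeed, $\phi$ and $\phi_x$ are both positive absorbed solutions near such a point, and $\phi_x/\phi\ge v^3/9x^2$ there. The correct local statement requires the equation in a ball of velocities that is larger by a fixed factor.

\begin{thm}\label{thm:local}
There exist $\eps>0$ and $K>1$, depending only on $n$, $\lambda$, $\Lambda$, with the following property. Let $\varphi\in C^1(\R^{n-1})$ satisfy $|\nabla\varphi|\le\eps$, and set
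\[
d(x)=x_n-\varphi(x'),\qquad\Omega=\{d>0\}.
\]
Given $\rho>0$ and $R\ge1$, let
\[
\OO=(-3\rho,3\rho)\times B_{3\rho}\times B_{KR},\qquad D=\OO\cap\{d>0\},
\]
and assume $|b|\le b_0$. Let $f$ and $g$ be absorbed solutions of the same equation, \eqref{div} or \eqref{nondiv}, in $D$, such that
\begin{equation}\label{hyp}
f\le1\ \text{ and }\ g\ge0\ \text{ in }D,\qquad g\ge1\ \text{ in }\OO\cap\{d\ge\delta_0\}.
\end{equation}
Then
\begin{equation}\label{concl}
f\le Cg\qquad\text{in }D\cap\bigl((-\rho,\rho)\times B_\rho\times B_R\bigr).
\end{equation}
The constants $\delta_0>0$ and $C$ depend only on $n$, $\lambda$, $\Lambda$, $b_0$, $\rho$, and $R$.
\end{thm}

The modulus of continuity of $\nabla\varphi$ does not enter the estimate. The elliptic theory would suggest that the size of the Lipschitz constant should not matter either. This is false.

\begin{thm}\label{thm:cone}
Let $n=3$ and let $\eps>0$ be arbitrary. There exist $\Lambda>1$ and $R\ge1$ with the following property. For all $K>1$, $\delta_0>0$, and $C>0$, there are a smooth convex $\varphi$ with $|\nabla\varphi|\le\eps$, a smooth function $1\le a\le\Lambda$, and absorbed solutions $f,g$ of \eqref{div} with $A=a\,{\rm Id}$ and $b=0$, for which \eqref{hyp} holds and \eqref{concl} fails, with $\rho=1$.
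\end{thm}

The same construction works in the circular cone $\{x_3>\eps|x'|\}$. We do not know whether smallness is needed when $n=2$, or when $A$ is constant.

A second departure from the elliptic theory is that boundedness of the quotient does not improve to continuity.

\begin{prop}\label{prop:disc}
Let $n=2$ and $\Omega=\{x_2>0\}$. There are matrices $A$, smooth for $x_2>0$ and arbitrarily close to ${\rm Id}$ in $L^\infty$, and absorbed solutions $f$ and $g>0$ of \eqref{div} with $b=0$, such that $f/g$ has no limit at any point of $\gamma_-$.
\end{prop}

To prove Theorem~\ref{thm:local} we sort the points $z$ by the vertical acceleration $2^j$ that the backward trajectory from $z$ needs in order to avoid the wall. Starting from a point where $f>Mg$, we build a chain of points along which $j$ decreases, while $M$ is lowered by summable amounts. The difficulty is that the chain could run off to large velocities. Each of its steps either turns the velocity away from the wall, or multiplies $f-Mg$ by a very large factor, or is very short. Flatness limits the total turning. A lower bound for $g$ in terms of the turning still to be done then shows that the remaining steps account for only a small part of the motion.

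Several ingredients are borrowed. Iterations on the difference between a solution and multiples of a reference function appear in \cite{K,RS,DS}, and the summable changes of $M$ follow the box method of \cite{BB,A}. Extending subsolutions by zero across the wall is an idea from \cite{S}. For Harnack chains along controlled trajectories, see \cite{CNP}.

Section~\ref{sec2} states the two local estimates through which the equation enters. Section~\ref{sec3} contains the lower bound for $g$, and Section~\ref{sec4} the proofs of Theorems~\ref{thm:local} and~\ref{thm:global}. The counterexamples are built in Section~\ref{sec5}. The two local estimates are proved in the Appendix.

\section{Two local estimates}\label{sec2}

We begin with the notion of solution.

\begin{defi}\label{defsol}
Let $\OO\subset\R^{1+2n}$ be open and $D=\{z\in\OO:x\in\Omega\}$.

An \emph{absorbed solution of \eqref{div}} is a distributional solution $f\in C(D)$, with $\nabla_vf\in L^2_{\rm loc}(D)$, which is bounded on $D\cap\mathcal K$ for each compact $\mathcal K\subset\OO$ and tends to zero at each point of $\gamma_-\cap\OO$.

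An \emph{absorbed solution of \eqref{nondiv}} is a pointwise solution $f\in C^2(D)\cap C(\overline D\cap\OO)$ which vanishes on $\gamma_-\cap\OO$.
\end{defi}

In both cases the absorbed solutions form a vector space. For \eqref{nondiv} our results are thus a priori estimates for classical solutions. For \eqref{div}, weak solutions with zero inflow in smooth domains are continuous up to the boundary \cite{S,Z}, and so they are absorbed solutions.

Until the proof of Theorem~\ref{thm:local} is complete, we work in its setting. Let $P\ge18$ be a parameter, to be fixed in \eqref{P}, and put
\[
\eps=\frac1{10P},\qquad K=84P^2,\qquad V=42PR,\qquad
\OO'=[-2\rho,2\rho]\times\overline{B_{2\rho}}\times\overline{B_V}.
\]
Thus $KR=2PV$. A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$, and not on $P$. By the \emph{data} we mean $n,\lambda,\Lambda,b_0,\rho,R,P$. We will often use that
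\begin{equation}\label{lip}
d(x+y)\le d(x)+y_n+\eps|y|\le d(x)+2|y|.
\end{equation}

The kinetic cylinders are
\[
Q_r(z_0)=\bigl\{-r^2<t-t_0\le0,\ |x-x_0-(t-t_0)v_0|<r^3,\ |v-v_0|<r\bigr\}.
\]
If $z\in Q_r(z_0)$, then $Q_s(z)\subset Q_{r+s}(z_0)$. The map
\begin{equation}\label{scale}
(t,x,v)\mapsto(t_0+r^2t,\ x_0+r^2tv_0+r^3x,\ v_0+rv)
\end{equation}
sends $Q_1=Q_1(0)$ onto $Q_r(z_0)$, preserves both classes of equations, and multiplies $b$ by $r$. We use only radii $r\le r_0:=\min\{1,\Lambda/b_0\}$, so that the rescaled drift is bounded by $\Lambda$.

The first estimate transports positivity along a trajectory.

\begin{lem}[Harnack chain]\label{lem:chain}
Let $g\ge0$ be a solution in $D$. Let $X\in C^{1,1}([0,S];\R^n)$ satisfy $|X''|\le\alpha$, and set $Z(\tau)=(t-\tau,X(\tau),-X'(\tau))$. If $r\le r_0$ and $\overline{Q_r(Z(\tau))}\subset D$ for all $\tau\in[0,S]$, then
\[
g(Z(S))\le\exp\bigl(C(1+Sr^{-2}+S\alpha^2)\bigr)\,g(Z(0)),
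\]
with $C$ universal.
\end{lem}

The second says that a solution which exceeds a level only in a thin set must be much larger nearby. This is the only place where the boundary condition is used.

\begin{lem}[Growth lemma]\label{lem:growth}
There is a universal $\eta\in(0,1/2)$ with the following property. Let $h$ be an absorbed solution, $k\ge0$, $z_0\in D$, $r\le r_0$, and $Q=Q_r(z_0)$, with $\overline Q\subset\OO$.
\begin{itemize}
\item[(a)] If $0<s\le\eta r^2$ and $h\le k$ on $D\cap Q\cap\{t=t_0-s\}$, then
\[
h(z_0)-k\le\tfrac1{16}\sup_{D\cap Q\cap\{t>t_0-s\}}(h-k)_+.
\]
\item[(b)] If $h\le k$ on $Q\cap\{d\ge\eta r^3\}$, then
\[
h(z_0)-k\le\tfrac1{16}\sup_{D\cap Q}(h-k)_+.
\]
\end{itemize}
\end{lem}

\section{Lower bound for positive solutions}\label{sec3}

In this section we bound $g(z)$ from below in terms of how far the backward free trajectory $\tau\mapsto x-\tau v$ goes into the wall. Set
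\[
L=30\,\eta^{-3/2}.
\]

\begin{defi}
For $z\in D$ and an integer $j\ge0$, let $U_j(z)$ be the smallest number $U\ge0$ such that
\begin{equation}\label{defU}
-d(x-\tau v)\le U\tau+2^j\tau^2+L\tau^{3/2}\qquad\text{for all }\tau\ge0.
\end{equation}
We define
\[
G_j=\bigl\{z\in D:\ U_j(z)=0,\ d(x)\ge\eta\,2^{-6j}\bigr\}.
\]
\end{defi}

Thus $U_j$ is the vertical velocity that is still missing when an acceleration of order $2^j$ is available. By \eqref{lip},
\begin{equation}\label{depth}
-d(x-\tau v)\le(v_n+\eps|v|)\,\tau-d(x).
\end{equation}
It follows that
\begin{equation}\label{Ubound}
U_j(z)\le U_0(z)\le(v_n+\eps|v|)_+\le2|v|,
\end{equation}
and that each $z\in D$ belongs to $G_j$ for all large $j$.

\begin{prop}\label{prop:lower}
There are a universal $C_1\ge1$, and $\delta_0,N>0$ depending only on the data, such that if $g$ satisfies \eqref{hyp}, $j\ge1$, and $z\in G_j\cap\OO'$, then
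\[
g(z)\ge\exp\Bigl(-C_1\sum_{i=0}^{j-1}2^iU_i(z)-Nj\Bigr).
\]
\end{prop}

\begin{proof}
\emph{Step 1.} We construct a trajectory. Write $U_i=U_i(z)$ and
\[
\psi(\tau)=\min_{0\le i\le j}\,(U_i+2^i\tau).
\]
This function is concave and increasing, $\psi(0)=0$, and
\begin{equation}\label{psi}
-d(x-\tau v)\le\tau\psi(\tau)+L\tau^{3/2}.
\end{equation}
If $\psi'(\tau)=2^i$ with $i\ge1$, then $U_i+2^i\tau\le U_{i-1}+2^{i-1}\tau$, and so $\tau\le2^{1-i}U_{i-1}$. Hence
\begin{equation}\label{action}
\int_0^1(\psi')^2\,d\tau\le1+4\sum_{i<j}2^iU_i.
\end{equation}

Let $\tau_1\le r_0^2$ be small, depending only on the data. Let $\tau_0=2^{-l}\tau_1$, where $l\ge1$ is the first integer for which $\tau_0\le\eta2^{-6j}/(8V)$. Then $l/j$ is bounded in terms of the data. Define $y$ by
\[
y(0)=0,\qquad y'(\tau)=8\psi(\tau)+8L\min\{\tau^{1/2},\tau\tau_0^{-1/2}\},
\]
and let $X(\tau)=x-\tau v+y(\tau)e_n$ and $Z(\tau)=(t-\tau,X(\tau),-X'(\tau))$. Since $y'$ is concave and $y'(0)=0$, we have $Z(0)=z$ and
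\begin{equation}\label{ylow}
y(\tau)\ge\tfrac12\tau y'(\tau)=4\tau\psi(\tau)+4L\tau^{3/2}\qquad\text{for }\tau\ge\tau_0.
\end{equation}

\emph{Step 2.} Let $\tau\in[0,\tau_1]$ and $r^2=\max\{\tau,\tau_0\}$. We check that $\overline{Q_r(Z(\tau))}\subset D$.

By \eqref{Ubound}, $\psi(\tau)\le2V+\tau$. So, if $\tau_1$ is small, the velocities in this cylinder are bounded by $18V$ and the cylinder lies in $\OO$. Its positions are within distance $r^3$ of the points
\[
x-(\tau+s)v+\bigl(y(\tau)+sy'(\tau)\bigr)e_n,\qquad0\le s\le r^2.
\]
If $\tau\le\tau_0$, then $d\ge d(x)-6V\tau_0>0$ in the cylinder. If $\tau\ge\tau_0$, then \eqref{psi}, \eqref{ylow}, and $\psi(2\tau)\le2\psi(\tau)$ give
\[
d\ge y(\tau)-2\tau\psi(2\tau)-L(2\tau)^{3/2}-2\tau^{3/2}\ge\tau^{3/2}.
\]
In particular, taking $\delta_0=\tau_1^{3/2}$, we have $g(Z(\tau_1))\ge1$.

\emph{Step 3.} We apply Lemma~\ref{lem:chain} on $[0,\tau_0]$ with radius $\sqrt{\tau_0}$, and on each interval $[\tau,2\tau]$, where $\tau=\tau_0,2\tau_0,\dots,\tau_1/2$, with radius $\sqrt\tau$. On the first interval $\tau_0\sup(y'')^2\le C$, because $4^j\tau_0\le1$. On the others, since $y''$ is nonnegative and nonincreasing,
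\[
\tau\sup_{[\tau,2\tau]}(y'')^2\le2\int_{\tau/2}^\tau(y'')^2.
\]
Therefore
\[
-\log g(z)\le Cl+C\int_0^{\tau_1}(y'')^2\le Cl+C\int_0^1(\psi')^2,
\]
with universal constants. We conclude by \eqref{action}.
\end{proof}

\section{Comparison up to the boundary}\label{sec4}

Here we prove Theorems~\ref{thm:local} and~\ref{thm:global}. The following proposition provides one step of the chain described in the Introduction.

\begin{prop}\label{prop:step}
There are a universal $c_1>0$, and $j_0$ depending only on the data, with the following property. Let $h$ be an absorbed solution, $j\ge j_0$, and $z\in(D\cap\OO')\setminus G_j$, with $h(z)>0$. Then there exist $\hat z\in D$ and $\delta>0$ such that
\begin{equation}\label{stepU}
U_i(z)\le U_i(\hat z)+\delta\qquad\text{for all }i\ge0,
\end{equation}
\begin{equation}\label{steptx}
|\hat t-t|+|\hat x-x|\le2PV2^{-j}\delta,
\end{equation}
and one of the following holds.
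\begin{itemize}
\item[(A)] $|\hat v-v|\le P\delta$, \ $\hat v_n\le v_n-\delta/5$, \ $\delta\le v_n+\eps|v|$, \ and $h(\hat z)\ge4h(z)$.
\item[(B)] $|\hat v-v|\le\delta$ \ and \ $h(\hat z)\ge4\exp(c_1P2^j\delta)\,h(z)$.
\item[(C)] $|\hat v-v|\le\delta\le(P2^j)^{-1}$ and $d(x)<\eta2^{-6j}$. Moreover, either $h(\hat z)\ge4h(z)$, or else $h(\hat z)\ge h(z)/2$ and $d(\hat x)\ge\eta2^{-6j}$.
\end{itemize}
\end{prop}

We call $\delta$ the \emph{size} of the step. The proof needs two lemmas. In both, a point $z$ is fixed, and another point $\hat z$ is described by
\[
\tau(\hat z)=t-\hat t,\qquad\xi(\hat z)=\hat x-x+\tau(\hat z)\,v.
\]
So $\xi$ is the deviation from the free trajectory. The first lemma treats the case in which this trajectory is deep inside the wall at time $T$.

\begin{lem}\label{lem:obstacle}
Let $h$ be an absorbed solution, and $z\in D$ with $h(z)>0$. Let $T,u>0$ satisfy
\[
d(x-Tv)\le-5uT,\qquad5u\ge L\sqrt T,\qquad r_1:=\sqrt{T/\eta}\le r_0.
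\]
Let
\[
W=\{\hat z:\ 0\le\tau\le T,\ |\hat v-v|\le Pu,\ |\xi|\le2PuT\},
\]
and assume that $\overline{Q_{r_1}(\hat z)}\subset\OO$ for all $\hat z\in W$. Then some $\hat z\in W\cap D$ satisfies one of the following.
\begin{itemize}
\item[(i)] $v_n-2u\le\hat v_n\le v_n-u$, \ $\xi_n\le2uT$, \ and $h(\hat z)\ge4h(z)$.
\item[(ii)] $h(\hat z)\ge4\exp\bigl(\eta P^2u^2/(72T)\bigr)\,h(z)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $m=\lfloor\eta P^2u^2/(36T)\rfloor$ and $r=r_1/\sqrt m$. Since $u\ge6\eta^{-3/2}\sqrt T$, we have $m\ge1$, and
\[
r_1\le u,\qquad r_1+3mr\le Pu,\qquad r_1^3+3mr^3\le4r_1^3\le uT,\qquad\eta r^2=T/m.
\]
We construct points $z^0=z,z^1,z^2,\dots$ of $D\cap\{\tau<T\}$ with $z^{i+1}\in Q^i$, where $Q^0=Q_{r_1}(z)$ and $Q^i=Q_r(z^i)$ for $i\ge1$. We stop as soon as $v^i_n\le v_n-u$ or $i=3m+1$.

Suppose that $z^0,\dots,z^i$ have been chosen and we have not stopped. Let $z^{i+1}$ be any point of $Q^i\cap\{\tau\le T\}$. Then $|v^{i+1}-v|\le Pu$ and $v^{i+1}_n\ge v_n-2u$. By the definition of the cylinders,
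\[
\Bigl|\xi(z^{i+1})+\sum_{l=0}^i(t^l-t^{l+1})(v^l-v)\Bigr|\le r_1^3+3mr^3\le uT.
\]
Since $v^l_n>v_n-u$ for $l\le i$, this gives $\xi_n\le2uT$ and $|\xi|\le2PuT$. Hence $z^{i+1}\in W$ and, by \eqref{lip},
\[
d(x^{i+1})\le d\bigl(x-\tau(z^{i+1})v\bigr)+4uT.
\]
In particular,
\begin{equation}\label{empty}
D\cap Q^i\cap\{\tau=T\}=\varnothing.
\end{equation}

By \eqref{empty} and Lemma~\ref{lem:growth}(a), with $k=0$ and $s=T=\eta r_1^2$, we can choose $z^1$ with $h(z^1)\ge8h(z)$. Put $w=h-4h(z)$, so that $w(z^1)\ge4h(z)$.

Given $z^i$ with $i\ge1$ and $w(z^i)>0$, let $s=\min\{T/m,\,T-\tau(z^i)\}$. If $w>w(z^i)/2$ at some point of $D\cap Q^i\cap\{t=t^i-s\}$, we take this point as $z^{i+1}$. By \eqref{empty}, we then have $\tau(z^{i+1})<T$ and $s=T/m$, so this case occurs fewer than $m$ times. Otherwise, Lemma~\ref{lem:growth}(a) with $k=4h(z)+w(z^i)/2$ gives a point $z^{i+1}$ with $\tau<T$ and $w(z^{i+1})\ge4w(z^i)$.

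Let $\hat z$ be the last point. If $\hat v_n\le v_n-u$, then (i) holds because $w(\hat z)>0$. If not, then $\hat z=z^{3m+1}$ and
\[
w(\hat z)\ge4^{2m}2^{-m}w(z^1)\ge4e^mh(z).
\]
Since $m\ge\eta P^2u^2/(72T)$, this gives (ii).
\end{proof}

The second lemma is a criterion for \eqref{stepU}.

\begin{lem}\label{lem:stable}
Let $z,\hat z\in D$ and $T,\delta>0$, with $S:=\tau(\hat z)\in[0,T]$. Put $\theta(\tau)=\xi(\hat z)-(\tau-S)(\hat v-v)$. Assume that
\[
-d(x-\tau v)\le\delta\tau\ \text{ for }0\le\tau\le T,\qquad
\theta_n(\tau)+\eps|\theta(\tau)|\le\delta\tau\ \text{ for }\tau\ge T.
\]
Then \eqref{stepU} holds.
\end{lem}

\begin{proof}
We verify \eqref{defU} for the index $i$ with $U=U_i(\hat z)+\delta$. For $\tau\le T$ this follows from the first assumption. For $\tau\ge T$ we have $\hat x-(\tau-S)\hat v=x-\tau v+\theta(\tau)$. Hence, by \eqref{lip},
\[
-d(x-\tau v)\le\delta\tau-d\bigl(\hat x-(\tau-S)\hat v\bigr)\le\delta\tau+U_i(\hat z)\tau+2^i\tau^2+L\tau^{3/2}.\qedhere
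\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
\emph{Case 1.} Assume $U_j(z)>0$. Let $T>0$ be the first time at which $-d(x-Tv)=2^jT^2+LT^{3/2}$, and let $5u=2^jT+L\sqrt T$. Then $-d(x-\tau v)\le5u\tau$ for $\tau\le T$, with equality at $T$. By \eqref{depth},
\begin{equation}\label{uT}
2^jT\le5u\le v_n+\eps|v|\le2V.
\end{equation}
The velocities in $W$ are thus bounded by $PV$, and $T\le2V2^{-j_0}$. So Lemma~\ref{lem:obstacle} applies if $j_0$ is large. Let $\hat z$ be the point it gives. Then $|\theta(\tau)|\le3Pu\tau$ for $\tau\ge T$.

If (i) holds, we also have $\theta_n(\tau)\le4u\tau$. Since $3\eps P\le1$, Lemma~\ref{lem:stable} applies with $\delta=5u$, and we obtain (A).

If (ii) holds, Lemma~\ref{lem:stable} applies with $\delta=6Pu$. By \eqref{uT}, $P^2u^2/T\ge P2^j\delta/30$, and we obtain (B) with $c_1=\eta/2160$.

In both cases $T\le2^{-j}\delta$ and $|\hat x-x|\le(V+2Pu)T\le PVT$, which gives \eqref{steptx}.

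\emph{Case 2.} Assume $U_j(z)=0$. Since $z\notin G_j$, we have $d(x)<\eta r^3$ with $r=4^{-j}$. If $h>h(z)/2$ at some point of $Q_r(z)\cap\{d\ge\eta r^3\}$, we take it as $\hat z$. Otherwise, Lemma~\ref{lem:growth}(b) with $k=h(z)/2$ gives $\hat z\in D\cap Q_r(z)$ with $h(\hat z)\ge4h(z)$.

Let $T=r^2$ and $\delta=(L+1)r$. For $\tau\le T$ we have $-d(x-\tau v)\le(2^jr^2+Lr)\tau\le\delta\tau$. For $\tau\ge T$ we have $|\theta(\tau)|\le2r\tau$. Thus Lemma~\ref{lem:stable} applies. The bound \eqref{steptx} follows from $\hat z\in Q_r(z)$, and $\delta\le(P2^j)^{-1}$ if $2^{j_0}\ge(L+1)P$. This is (C).
\end{proof}

In case (A) the velocity may move by $P\delta$, while \eqref{stepU} loses only $\delta$. This is what allows us to take $P$ large in the next proof.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $C_2=12+6/c_1$, and fix
\begin{equation}\label{P}
P=94\,C_1C_2.
\end{equation}
Take $\delta_0$ and $N$ from Proposition~\ref{prop:lower}. Choose $j_*\ge\max\{j_0,1\}$, depending only on the data, so that
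\begin{equation}\label{jstar}
(N+1)\sum_{j>j_*}j2^{-j}\le1,\qquad82\,PVR\,2^{-j_*}\le\rho.
\end{equation}
Suppose that $f(z)>Mg(z)$ for some $M\ge1$ and some $z\in D$ with $|t|<\rho$, $|x|<\rho$, and $|v|<R$. We will bound $M$ in terms of the data.

\emph{Step 1. The chain.} Choose $J>j_*$ with $z\in G_J$. Set $z^{(J)}=z$, $M_J=M$, and $M_{j-1}=M_j-2^{-j}$, so that $M_j\ge M-1\ge0$.

Let $j>j_*$, and suppose that $z^{(j)}\in G_j\cap\OO'$ satisfies $f(z^{(j)})>M_jg(z^{(j)})$. The absorbed solution $h=f-M_{j-1}g$ satisfies $h\le1$ in $D$. By Proposition~\ref{prop:lower},
\[
h(z^{(j)})\ge2^{-j}g(z^{(j)})\ge e^{-E_j},\qquad
E_j:=C_1\sum_{i<j}2^iU_i(z^{(j)})+(N+1)j.
\]
Starting at $z^{(j)}$, we apply Proposition~\ref{prop:step} repeatedly, to $h$ and with index $j-1$, until we reach a point of $G_{j-1}$. We call this point $z^{(j-1)}$. Since $h$ stays positive, $f>M_{j-1}g$ there. These steps, possibly none, form \emph{stage $j$}. The construction can continue as long as the points stay in $\OO'$, and we will show in Step~3 that they do.

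\emph{Step 2. One stage.} Each step multiplies $h$ by at least $4$, except for some steps of type (C), which multiply it by at least $1/2$. Two exceptional steps cannot be consecutive, because of the conditions on $d$ in (C). Hence, after $l$ steps of stage $j$,
\[
1\ge e^{-E_j}\,2^{(l-3)/2}\exp\Bigl(c_1P2^{j-1}\sum_{\text{type (B)}}\delta\Bigr).
\]
As $E_j\ge1$, we get $l\le6E_j$, so the stage is finite. We also get $c_1P2^{j-1}\sum_{\text{(B)}}\delta\le3E_j$. Each step of type (C) has size at most $(P2^{j-1})^{-1}$. Therefore, at any moment of stage $j$, the steps made so far in this stage satisfy
\begin{equation}\label{stage}
\sum_{\text{types (B), (C)}}\delta\le\frac{C_2}P\,2^{-j}E_j.
\end{equation}

\emph{Step 3. The chain stays in $\OO'$.} Consider a finite initial portion of the chain whose points, except possibly the last one, are in $\OO'$. Suppose that its last step belongs to stage $k$. Let $\Sigma_A$ be the total size of its steps of type (A), and $\Sigma_B$ that of all its other steps.

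Let $\tilde z$ be one of its points, and let $\Sigma'_A$ be the total size of the steps of type (A) made before reaching $\tilde z$. Then
\begin{equation}\label{vel}
|\tilde v|\le R+P\Sigma_A'+\Sigma_B,\qquad\tilde v_n\le R-\tfrac15\Sigma_A'+\Sigma_B.
\end{equation}
Since $\eps P=1/10$, it follows that
\[
\tilde v_n+\eps|\tilde v|\le2(R+\Sigma_B)-\tfrac1{10}\Sigma'_A.
\]
We use this at the starting point of the last step of type (A), if there is one. The size of that step is at most $\tilde v_n+\eps|\tilde v|$. We also use it at $z^{(k)}$, together with \eqref{Ubound}. This gives
\begin{equation}\label{SA}
\Sigma_A\le20(R+\Sigma_B),\qquad U_0(z^{(k)})\le2(R+\Sigma_B).
\end{equation}

For $l>k$, let $\sigma_l$ be the total size of stage $l$. Let $k\le j\le J$ and $i<j$. By \eqref{stepU}, and since $U_i(z^{(i)})=0$,
\[
U_i(z^{(j)})\le
\begin{cases}
\sum_{i<l\le j}\sigma_l&\text{if }i\ge k,\\[2pt]
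U_0(z^{(k)})+\sum_{k<l\le j}\sigma_l&\text{if }i<k.
\end{cases}
\]
For each $l$ we have $\sum_{j\ge l}\sum_{i<l}2^{i-j}\le2$. Hence, by \eqref{SA},
\[
\sum_{j=k}^J\sum_{i<j}2^{i-j}U_i(z^{(j)})\le2(\Sigma_A+\Sigma_B)+2U_0(z^{(k)})\le46(R+\Sigma_B).
\]
We now add \eqref{stage} over the stages. Using \eqref{jstar} and \eqref{P}, we find
\[
\Sigma_B\le\frac{C_2}P\bigl(46C_1(R+\Sigma_B)+1\bigr)\le\frac12(R+\Sigma_B).
\]
Thus $\Sigma_B\le R$ and $\Sigma_A\le40R$. By \eqref{vel}, the last point has speed at most $42PR=V$. By \eqref{steptx} and \eqref{jstar}, its time and position are within $\rho$ of those of $z$. So it belongs to $\OO'$, and by induction the whole chain does.

\emph{Step 4. Conclusion.} After finitely many steps we reach a point of $G_{j_*}\cap\OO'$ at which $1\ge f>(M-1)g$. By Proposition~\ref{prop:lower} and \eqref{Ubound},
\[
M\le1+\exp\bigl(2^{j_*+1}C_1V+Nj_*\bigr).\qedhere
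\]
\end{proof}

The global statement follows by covering.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $z\in D$ with $t>t_*$. Since $\Omega$ is connected, there is a smooth curve $X:[0,t-t_*]\to\Omega$ such that $(X,-X')$ goes from $(x,v)$ to $(x_*,v_*)$. Small perturbations of $X$ serve for all points near $z$. By Lemma~\ref{lem:chain}, on each compact subset of $D\cap\{t>t_*\}$ we have
\begin{equation}\label{interior}
g\ge c\,g(z_*),
\end{equation}
where $c>0$ depends on the coefficients only through $\lambda,\Lambda,b_0$.

Take $R\ge1$ with $|v|<R$ on $\mathcal K$, and let $(t_0,x_0,v_0)\in\mathcal K$ with $x_0\in\partial\Omega$. We translate $(t_0,x_0)$ to the origin and rotate $x$ and $v$ simultaneously. For small $\rho$, the set $\Omega$ then agrees in $B_{4\rho}$ with a domain as in Theorem~\ref{thm:local}, and the closure of $\OO\cap\{d\ge\delta_0\}$ is a compact subset of $D\cap\{t>t_*\}$. We may assume $g(z_*)>0$ and $f\not\equiv0$. By \eqref{interior}, Theorem~\ref{thm:local} applies to $\pm f/\|f\|_{L^\infty}$ and $g/(cg(z_*))$.

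Finitely many of the resulting neighborhoods cover $\mathcal K\cap\{x\in\partial\Omega\}$. On the rest of $\mathcal K$ the estimate follows from \eqref{interior}.
\end{proof}

\section{Counterexamples}\label{sec5}

We first prove Theorem~\ref{thm:cone}. We make the diffusion large along an accelerating spiral whose tangent lines all hit the wall. The most likely way to survive is then to follow the spiral up to large velocities.

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
For $\sigma>0$, let
\[
\varphi_\sigma(x')=\eps\sqrt{|x'|^2+\sigma^2},\qquad\Omega_\sigma=\{x_3>\varphi_\sigma(x')\}=\sigma\Omega_1.
\]

\emph{Step 1. The spiral.} For $\tau>0$ and $x,w\in\R^3$, define
\[
\Gamma(\tau)=\tau^{4/3}\bigl(\cos(3\log\tau),\,\sin(3\log\tau),\,2\eps\bigr),
\]
\[
\xi=\tau^{-4/3}(x-\Gamma(\tau)),\qquad\zeta=\tau^{-1/3}(w-\dot\Gamma(\tau)),\qquad\Theta=|\xi|^2+|\zeta|^2.
\]
Let $\mathcal R=\{\tau\ge1,\ \Theta\le\kappa^2\}$. The vertical component of $\dot\Gamma$ is $\frac83\eps\tau^{1/3}$, and its horizontal component has length greater than $3\tau^{1/3}$. So we can fix $\kappa=\kappa(\eps)>0$ such that
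\begin{equation}\label{road}
x\in\Omega_1,\qquad|w|\ge\tau^{1/3},\qquad w_3-\eps|w'|\le-\tfrac\eps4\tau^{1/3}\qquad\text{in }\mathcal R.
\end{equation}

Let $X$ be a curve with $(\tau,X(\tau),\dot X(\tau))\in\mathcal R$. By \eqref{road}, if $\ell=\ell(\eps)\ge2$ is large, the point $X(\tau)+(\ell-1)\tau\dot X(\tau)$ is at distance at least $\tau^{4/3}$ from $\Omega_1$. By Taylor's formula and the Cauchy--Schwarz inequality,
\begin{equation}\label{leave}
X(\ell\tau)\in\overline{\Omega_1}\quad\Longrightarrow\quad\int_\tau^{\ell\tau}|\ddot X|^2\ge c_\eps\tau^{-1/3}.
\end{equation}

Suppose instead that $\ddot X=\ddot\Gamma$ from time $\tau$ on. Along the curve,
\[
\frac{d\Theta}{d\log\tau}=-\tfrac83|\xi|^2+2\xi\cdot\zeta-\tfrac23|\zeta|^2\le-\tfrac14\Theta.
\]
Hence the curve remains in $\mathcal R$, and $\Theta\le e^{-1/\Lambda}\kappa^2$ after time $e^{4/\Lambda}\tau$. Let $a$ be a smooth function of $\Theta$ with $1\le a\le\Lambda$, such that $a=\Lambda$ for $\Theta\le e^{-1/\Lambda}\kappa^2$ and $a=1$ for $\Theta\ge\kappa^2$. Since $|\ddot\Gamma|^2$ is a constant multiple of $\tau^{-4/3}$, along this curve we have
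\begin{equation}\label{follow}
\int_\tau^\infty\frac{|\ddot X|^2}a\le\frac{C_\eps}\Lambda\,\tau^{-1/3}\le\frac{c_\eps}2\,\tau^{-1/3},
\end{equation}
once $\Lambda=\Lambda(\eps)$ is fixed large enough.

\emph{Step 2. Comparison of actions.} Let $R=|\dot\Gamma(1)|+1$. Given $K$, let $\bar R=KR+1$ and $\bar\tau=\ell\bar R^3$. For curves $X\in C^1([1,\bar\tau])$ with $X(1)=\Gamma(1)$ and $\dot X(1)=\dot\Gamma(1)$, set
\[
\mathcal I(X)=\frac14\int_1^{\bar\tau}\frac{|\ddot X|^2}{a(\tau,X,\dot X)}\,d\tau,
\]
with $\mathcal I(X)=\infty$ if $X\notin H^2$. Let $\mathcal F$ be the closed set of such curves which stay in $\overline{\Omega_1}$ and satisfy $|\dot X|\le\bar R$. Let $\mathcal G$ be the open set of those which stay in $\Omega_1$ and satisfy $|\dot X(\bar\tau)|>\bar R$. A curve which quickly comes to rest shows that $\inf_{\mathcal F}\mathcal I<\infty$. We claim that
\begin{equation}\label{gap}
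\inf_{\mathcal G}\mathcal I\le\inf_{\mathcal F}\mathcal I-\frac{c_\eps}{8\bar R}.
\end{equation}

Let $X\in\mathcal F$ have finite action, and let $\tau$ be its last time in $\mathcal R$. By \eqref{road}, $\tau\le\bar R^3$, so $\ell\tau\le\bar\tau$. After time $\tau$ we have $a=1$ along $X$. We replace that part of $X$ by the $C^1$ continuation with $\ddot X=\ddot\Gamma$. By \eqref{leave} and \eqref{follow}, this lowers the action by at least $c_\eps\tau^{-1/3}/8\ge c_\eps/(8\bar R)$. The new curve stays in $\overline{\Omega_1}$, and its final speed is at least $\bar\tau^{1/3}>\bar R$. Adding the function $\theta(\,\cdot-1)^2e_3$, with $\theta>0$ small, puts it in $\mathcal G$ and changes the action arbitrarily little. This proves \eqref{gap}.

\emph{Step 3. The solutions.} We multiply $a-1$ by a cutoff in $\tau>0$ which equals $1$ on $[1,\bar\tau]$, so that $a-1\in C_c^\infty(\R^7)$. Let $a_\sigma(t,x,v)=a(-t/\sigma,x/\sigma,-v)$. Consider the diffusion $(t-s,X_s,V_s)$ started at $z$ and given by
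\[
dX_s=-V_s\,ds,\qquad dV_s=\sqrt{2a_\sigma}\,dB_s+\nabla_va_\sigma\,ds,
\]
where $B_s$ is a Brownian motion. Let $f(z)$ be the probability that it leaves $(-4,4)\times\Omega_\sigma\times B_{\bar R}$ through $\{|v|=\bar R\}$, and $g(z)$ the probability that it leaves through $\{t=-4\}$. These functions take values in $[0,1]$ and solve \eqref{div} with $A=a_\sigma{\rm Id}$ and $b=0$. They are smooth by H\"ormander's theorem. They tend to zero on $\gamma_-$, because the process started near an incoming point leaves $\Omega_\sigma$ in a short time with probability close to $1$.

For small $\sigma$ we have $a_\sigma=1$ in $\{d\ge\delta_0/2\}$. Hence, on $\OO\cap\{d\ge\delta_0\}$, the function $g$ is at least the probability that the process with $a\equiv1$ keeps $|X_s-x|<\delta_0/(2+2\eps)$ and $|V_s|<\bar R$ for $s\le7$. By the support theorem and compactness, $g\ge c_0$ there, with $c_0>0$ independent of $\sigma$. So $f$ and $g/c_0$ satisfy \eqref{hyp}.

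Finally, we start the process at $z_\sigma=(-\sigma,\sigma\Gamma(1),-\dot\Gamma(1))$. In the time $\tau=1+s/\sigma$, the pair $(\tilde X,\tilde W)=(X/\sigma,-V)$ satisfies
\[
d\tilde X=\tilde W\,d\tau,\qquad d\tilde W=\sqrt{2\sigma a}\,d\tilde B+\sigma\nabla_wa\,d\tau.
\]
For small $\sigma$ we have $g(z_\sigma)\le\mathbb P(\tilde X\in\mathcal F)$ and $f(z_\sigma)\ge\mathbb P(\tilde X\in\mathcal G)$. The Freidlin--Wentzell theorem \cite[Section~5.6]{DZ} gives
\[
\limsup_{\sigma\to0}\sigma\log g(z_\sigma)\le-\inf_{\mathcal F}\mathcal I,\qquad
\liminf_{\sigma\to0}\sigma\log f(z_\sigma)\ge-\inf_{\mathcal G}\mathcal I.
\]
Here the drift $\sigma\nabla_wa$ is removed by Girsanov's theorem, with a density whose moments of all orders stay bounded. Only bounded sets of paths are needed, so the coefficient $\tilde W$ may be truncated. By \eqref{gap}, $f(z_\sigma)/g(z_\sigma)\to\infty$, and \eqref{concl} fails for small $\sigma$.
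\end{proof}

The second example is explicit.

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Write $x=x_2$, $v=v_2$, and $\xi=vx^{-1/3}$. The function $\phi$ of the Introduction has the form $\phi=x^{1/6}\Phi(\xi)$. Here $\Phi$ is smooth, bounded below by a positive constant on $(-\infty,1]$, and comparable to $\xi^{-5/2}e^{-\xi^3/9}$ on $[1,\infty)$; see \cite{GJW} and \cite[Section~1]{KW2}.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $\theta>0$, put
\[
p=\theta\,v\,\chi(\xi)\sin(\log x),\qquad g=\phi,\qquad f=(v_1-p)\,\phi,\qquad
A=\begin{pmatrix}1&\beta\\\beta&1\end{pmatrix}.
\]
For any $\beta=\beta(x,v)$, the function $g$ solves \eqref{div}. A direct computation shows that $f$ solves it if and only if
\[
\bigl((\beta-p_v)\phi^2\bigr)_v=-v\,p_x\,\phi^2.
\]
We therefore take
\[
\beta=p_v+\phi(x,v)^{-2}\int_v^\infty w\,p_x(x,w)\,\phi(x,w)^2\,dw.
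\]
Since $|p_v|\le C\theta$ and $|vp_x|\le C\theta v^2x^{-1}\mathbf 1_{\{\xi>1\}}$, we get
\[
|\beta|\le C\theta+C\theta\,\Phi(\xi)^{-2}\int_{\max\{\xi,1\}}^\infty\zeta^2\Phi(\zeta)^2\,d\zeta\le C\theta.
\]
Both $f$ and $g$ are locally bounded and vanish on $\gamma_-$. Near any point of $\gamma_-$ we have $f/g=v_1-\theta v_2\sin(\log x_2)$, which has no limit there.
\end{proof}

\appendix
\section{Growth lemma and Harnack chains}

We prove here Lemmas~\ref{lem:growth} and~\ref{lem:chain}. Write $Y=\partial_t+v\cdot\nabla_x$. After the change of variables \eqref{scale} and division of $d$ by $r^3$, we may work in $Q_1$, with $|b|\le\Lambda$. Now $d=x_n-\varphi(t,x')$, where $\varphi\in C^1$ and $|\nabla_{x'}\varphi|\le1$, and $\gamma_-=\{d=0,\ Yd>0\}$.

\begin{proof}[Proof of Lemma~\ref{lem:growth} for equation \eqref{div}]
We use the local bound of \cite[Proposition~12]{GM}: every nonnegative weak subsolution $w$ in a neighborhood of $\overline{Q_{3/4}}$ satisfies
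\begin{equation}\label{DG}
\|w\|_{L^\infty(Q_{1/2})}\le C\|w\|_{L^2(Q_{3/4})},
\end{equation}
with $C$ universal. A bounded $w$ is a weak subsolution if $\nabla_vw\in L^2$ and $\beta(w)$ is a distributional subsolution for every convex nondecreasing $\beta\in C^2$.

We extend $A$ by $\lambda\,{\rm Id}$ and $b$ by $0$ outside $D$, and we check that $w=(h-k)_+\mathbf 1_D$ is a weak subsolution. Let $F$ be convex and nondecreasing, with $F=0$ on $(-\infty,k]$. By the chain rule, $F(h)$ is a distributional subsolution in $D$. We test with $\zeta\,\chi(d/\theta)$, where $\zeta\ge0$ is a test function and $\chi$ increases smoothly from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. The cutoff does not depend on $v$. So it produces only one extra term, which is at most
\[
\int F(h)\,\zeta\,(Yd)_+\,\theta^{-1}\chi'(d/\theta)\,dz.
\]
We substitute $x_n=\varphi+\theta y$. Since $F(h)$ is bounded and tends to zero on $\gamma_-$, the integral tends to zero as $\theta\to0$, by dominated convergence.

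Taking first $F(h)=(h-k)_+^2$ and keeping the dissipation term, we obtain the usual energy estimate up to $\{d=0\}$. Hence $\nabla_vw\in L^2_{\rm loc}$. Taking next $F(h)=\beta((h-k)_+)-\beta(0)$, we obtain the required inequalities.

In case (b), $w$ vanishes in $Q_1$ outside $\{0<d<\eta\}$. This set has measure at most $C\eta$, by Fubini's theorem in $x_n$. So \eqref{DG} and the continuity of $h$ at the origin give $w(0)\le C\eta^{1/2}\sup_{Q_1}w$.

In case (a), $w(t,\cdot)\to0$ in $L^1(B_1\times B_1)$ as $t\downarrow-s$, by dominated convergence. A cutoff in time then shows that $w\mathbf 1_{\{t>-s\}}$ is also a weak subsolution. Its support in $Q_1$ has measure at most $C\eta$, and we conclude in the same way.
\end{proof}

For equation \eqref{nondiv} we need a comparison principle and a barrier. Let $\LL=Y-{\rm tr}(AD_v^2)-b\cdot\nabla_v$. For a compact set $E\subset\overline{Q_1}$, let $\partial'E$ be its boundary relative to $\{t\le0\}$.

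\begin{lem}[Comparison]\label{lem:comp}
Let $h$ be an absorbed solution of \eqref{nondiv}, and $k\ge0$. Let $\Psi$ be smooth, with $\Psi\ge0$ and $\LL\Psi\ge0$ in $D\cap E$. If $h-k\le\Psi$ on $D\cap\partial'E$, then $h-k\le\Psi$ in $D\cap E$.
\end{lem}

\begin{proof}
Otherwise, $w=h-k-\Psi-\theta(t+1)$ has a positive supremum in $D\cap E$ for some $\theta>0$. For $\delta>0$, the function $w+\delta\log d$ attains its maximum over $D\cap E$ at a point $z_\delta$, and $w(z_\delta)\to\sup w>0$ as $\delta\to0$. So $z_\delta\notin\partial'E$ for small $\delta$, and at this point
\[
0\le\LL(w+\delta\log d)\le-\theta+\delta\,Yd/d.
\]
Hence $Yd(z_\delta)>0$ and $d(z_\delta)\to0$. Every limit point of $z_\delta$ lies in $\{d=0,\ Yd\ge0\}=\overline{\gamma_-}$, where $h=0$. This contradicts $\lim w(z_\delta)>0$.
\end{proof}

\begin{lem}[Barrier]\label{lem:barrier}
Let $X:[-1,0]\to\R^n$ be smooth, and $\kappa\in(0,1)$. There are $\mu,\omega\ge1$, depending only on $n,\lambda,\Lambda,\kappa$, and $\sup|X''|$, with the following property. Set
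\[
\xi=x-X(t),\qquad p=v-X'(t)-\mu\xi,\qquad q=\kappa^2-\mu^2|\xi|^2-|p|^2.
\]
Then $\LL\bigl(e^{-\omega(t+1)}q^2\bigr)\le0$ in $\{q\ge0\}$.
\end{lem}

\begin{proof}
We have $Y\xi=p+\mu\xi$ and $Yp=-X''-\mu(p+\mu\xi)$. Hence, in $\{q\ge0\}$,
\[
\LL q\le-2\mu(\kappa^2-q)+4\mu|p|^2+C,
\]
with $C$ independent of $\mu$. Choose $\mu$ with $2\mu\kappa^2\ge C$. Then
\[
\LL(q^2)\le4\mu q^2+8|p|^2(\mu q-\lambda)\le(4\mu+2\mu^2/\lambda)\,q^2,
\]
and we take $\omega=4\mu+2\mu^2/\lambda$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:growth} for equation \eqref{nondiv}]
Let $H$ be the supremum in the statement. For (a), we apply Lemma~\ref{lem:comp} with
\[
E=\overline{Q_1}\cap\{t\ge-s\},\qquad\Psi=H\bigl(|x|^2+|v|^2+C(t+s)\bigr),
\]
where $C=2+2(n+1)\Lambda$. This gives $h(0)-k\le C\eta H$.

For (b), assume first only that $h\le k$ on $Q_1\cap\{d\ge1/20\}$. Let $\bar x=e_n/10$ if $d(-1/2,0)\ge0$, and $\bar x=-e_n/10$ otherwise. On the set $\{t=-1/2,\ |x-\bar x|\le1/40\}$ we have $d\ge1/20$ in the first case and $d<0$ in the second. Take $X(t)=4t^2\bar x$ and $\kappa=1/40$ in Lemma~\ref{lem:barrier}. Then Lemma~\ref{lem:comp} applies with
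\[
E=\{-1/2\le t\le0,\ q\ge0\}\subset Q_1,\qquad\Psi=H\bigl(1-e^{-\omega(t+1)}q^2\bigr).
\]
It gives $h(0)-k\le(1-c)H$, with $c>0$ universal.

Now choose an integer $m$ with $(1-c)^m\le1/16$, and let $\eta\le1/(20m^3)$. The estimate just proved applies in every cylinder $Q_{1/m}(z)\subset Q_1$ with $z\in D$. Using it $m$ times, we obtain (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
We use the interior Harnack inequality in the following form. There are universal $\kappa,\Delta\in(0,1)$ and $C$ such that every nonnegative solution in a neighborhood of $\overline{Q_1}$ satisfies
\begin{equation}\label{harnack}
\sup_{Q_\kappa(-\Delta,0,0)}g\le C\,g(0).
\end{equation}
For \eqref{div} this is proved in \cite{GIMV}; see also \cite[Theorem~5]{GM}. For \eqref{nondiv} it follows from the Harnack inequality of \cite{HZ}, after the reflection $(t,x)\mapsto(-t,-x)$. The placement of the cylinders in \cite{HZ} is immaterial. Applied at a small scale around a point $z\in Q_\kappa(-\Delta,0,0)$, that inequality gives $g\ge cg(z)$ on a nearby ball of universal radius, and the barrier of Lemma~\ref{lem:barrier} carries this bound to the origin.

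Divide $[0,S]$ into
\[
m=\bigl\lceil S\Delta^{-1}\max\{r^{-2},\alpha^2\kappa^{-6}\}\bigr\rceil
\]
intervals of equal length $\Delta s^2$. Then $s\le r$ and $\alpha s\le\kappa^3$. Over each interval the velocity changes by at most $\alpha\Delta s^2<\kappa s$, and the position deviates from free transport by at most $\alpha\Delta^2s^4/2<(\kappa s)^3$. So \eqref{harnack}, rescaled to $Q_s(Z(\tau))$, gives $g(Z(\tau+\Delta s^2))\le Cg(Z(\tau))$. Therefore $g(Z(S))\le C^mg(Z(0))$.
\end{proof}

\end{document}
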